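\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\qq}{\mathsf{q}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\lr}[1]{\langle #1\rangle}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}

\begin{document}

\title[A closed formula for the $\kappa$ classes]
{A closed formula for the $\kappa$ classes of the moduli space of $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
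Pandharipande and Yin proved, by induction over the Noether-Lefschetz strata, that the $\kappa$ classes of the moduli space of $K3$ surfaces are combinations of Noether-Lefschetz cycles. We determine such combinations in closed form, in Chow, for every degree, codimension and lattice polarization. The coefficients are built from $\eta^{-24}$ and from two mock theta functions, of weights $1/2$ and $3/2$.

All $\kappa$ classes are contractions of a single cubic class on the third fiber product of the universal surface. We compute the cubic class by comparing flops with the wall-crossing of indefinite theta series. As consequences, the $\kappa$ ring lies in the span of Kudla's Heegner cycles, and the universal Beauville-Voisin decomposition takes a closed form in cohomology.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

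\subsection{$\kappa$ classes}
Let $\M_{2\ell}$ be the moduli stack of complex $K3$ surfaces $X$ with a primitive nef class $H$ of degree $\lr{H,H}=2\ell>0$. It is smooth and Deligne-Mumford, but not separated. For a lattice $\Lambda$ containing $H$, a {\it Noether-Lefschetz locus}
$$\M_\Lambda\to\M_{2\ell}$$
is a connected component of the stack of pairs $(X,H)$ equipped with a primitive embedding $\Lambda\subset\Pic(X)$ fixing $H$. We allow $\Lambda=\Z H$. The universal surface over any of these stacks is written $\pi:\X\to\M_\Lambda$. Let $c_2$ be the second Chern class of the relative tangent bundle, and let $\lambda$ be the Hodge class. Chow and Picard groups are taken with complex coefficients.

Each $L\in\Lambda_\Q$ extends uniquely to a divisor class $\LL\in\A^1(\X)$ satisfying $\pi_*(\LL\cdot c_2)=0$. The $\kappa$ classes are
$$\kappa_{[L_1,\ldots,L_a;b]}\,=\,\pi_*\big(\LL_1\cdots\LL_a\cdot c_2^b\big)\ \in\ \A^{a+2b-2}(\M_\Lambda)\,.$$
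The extensions of $L$ used in \cite{MOP,PY} differ from $\LL$ by divisors of the base, so the corresponding $\kappa$ classes are obtained from ours by binomial expansion.

Marian, Oprea and Pandharipande \cite{MOP} conjectured that the $\kappa$ classes are combinations of Noether-Lefschetz loci, and Pandharipande and Yin \cite{PY} proved the conjecture. Their proof solves linear systems on each stratum and then passes to the deeper strata. It does not yield a general expression for the coefficients. Our purpose is to give one.

\subsection{Heegner cycles}\label{heeg}
A {\it Heegner vector} of $(X,H)$ is the orthogonal projection $v\in H^\perp$ of a class $\beta\in\Pic(X)$. It has the invariants
$$m=-\tfrac12\lr{v,v}\geq0\,,\qquad \mu=\lr{\beta,H}\in\Z/2\ell\,.$$
The vectors with $(m,\mu)=(1,0)$ are the roots orthogonal to $H$. For any root $\delta\in\Pic(X)$, we set $\epsilon(\delta)=1$ if $\delta$ is effective and $\epsilon(\delta)=-1$ otherwise.

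Consider the stack of points of $\M_\Lambda$ together with $k$ Heegner vectors. Each connected component is smooth, and is finite and unramified over $\M_\Lambda$ of some codimension $k-i$. We give it the class $(-\lambda)^i$. If $\phi$ is a locally constant function supported on finitely many components, we denote the push-forward of these classes, weighted by $\phi$, by
$$\sum_{v_1,\ldots,v_k}\phi(v_1,\ldots,v_k)\,[v_1,\ldots,v_k]\ \in\ \A^k(\M_\Lambda)\,.$$
For example, $[0]=-\lambda$. We use the same notation for sums over roots. On $\M_{2\ell}$, the sum over all tuples with a given Gram matrix and given residues $\mu_i$ is a {\it Heegner cycle}. The Heegner cycles are the Fourier coefficients of Kudla's Siegel modular form of genus $k$ and weight $21/2$, see \cite{Ku,BR}.

\subsection{Mock theta functions}\label{mock}
Let $q=e^{2\pi i\tau}$ and $y=\operatorname{Im}\tau$, and write
$$\sum_{n\geq-1}N(n)\,q^n\,=\,\eta(\tau)^{-24}\,=\,q^{-1}+24+324q+\ldots\,.$$
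For a vector $\beta$ in a quadratic space of dimension 22, the cubic form
$$h_\beta(x)\,=\,\lr{\beta,x}^3-\tfrac18\lr{\beta,\beta}\lr{x,x}\lr{\beta,x}$$
is harmonic. Our formula is based on a regularization of the divergent sum
\begin{equation}\label{div}
\frac14\sum_{\beta}\sgn\lr{\beta,H}\;N\big(\tfrac12\lr{\beta,\beta}\big)\;h_\beta\;[\beta]\,.
\end{equation}
The sum \eqref{div} serves only to motivate the following definitions.

Let $E(u)=2\int_0^ue^{-\pi t^2}dt$ and $\sgn(0)=0$. For $\mu\in\Z/2\ell$, expand
$$R_\mu(\tau,w)=\sum_{r\equiv\mu}\left(E\Big(\big(r+\tfrac{\ell w}{2\pi y}\big)\sqrt{y/\ell}\Big)-\sgn r\right)q^{-r^2/4\ell}e^{rw}\,=\,R^0_\mu+R^1_\mu\, w+\ldots\,.$$
For $j=0,1$, we choose holomorphic series with finite principal parts,
$$G^j_\mu(\tau)=\sum_{\nu\in\Q} g^j_\mu(\nu)\,q^\nu\,,$$
for which $(G^j_\mu+R^j_\mu)_\mu$ transforms with weight $j+\frac12$ under the Weil representation of the form $-\mu^2/4\ell$. Such series exist, see Section \ref{jac}. They replace the divergent sums $\sum_{r\equiv\mu}\sgn(r)\,r^jq^{-r^2/4\ell}$. For $\ell=1$, we may take $G^0=0$ and $G^1$ to be 4 times the generating series of the Hurwitz class numbers.

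Let $v$ be a Heegner vector with invariants $(m,\mu)$. For $x\in H^2(X,\C)$, put
$$a=\lr{v,x}\,,\qquad w=\frac{\lr{H,x}}{2\ell}\,,\qquad \varrho=4\ell(n+m)\,,$$
$$P_n^0=a^3+3\varrho\, aw^2-\tfrac n4\lr{x,x}\,a\,,\qquad
P_n^1=3a^2w+\varrho\, w^3-\tfrac n4\lr{x,x}\,w\,.$$
We define cubic forms on $H^2(X,\C)$ by
\begin{equation}\label{Psi}
\Psi_v\,=\,\frac14\sum_{n\geq-1}N(n)\Big(g^0_\mu(-n-m)\,P_n^0+g^1_\mu(-n-m)\,P^1_n\Big)\,,
\end{equation}
$$\Phi_v=\begin{cases}\Psi_v+\frac14\epsilon(v)\,h_v&\text{if }(m,\mu)=(1,0)\,,\\ \Psi_v&\text{otherwise}\,.\end{cases}$$
The sum \eqref{Psi} is finite and vanishes for large $m$. The vectors $\beta=v\pm\frac{\sqrt\varrho}{2\ell}H$ have square $2n$, and $h_\beta=P^0_n\pm\sqrt\varrho\,P_n^1$. Hence $P^0_n$ and $P_n^1$ are harmonic (by continuity in $n$ when $\varrho=0$), and so is $\Phi_v$.

\subsection{The algebra of a cubic form}\label{alg}
Let $W$ be a nondegenerate quadratic space of dimension 22, and let $c(x)=c(x,x,x)$ be a harmonic cubic form on $W$. Define symmetric operators $c_x$ and $B$ by
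$$\lr{c_xy,z}=c(x,y,z)\,,\qquad \lr{Bx,y}=\tr(c_xc_y)\,.$$
Define scalars $s,f$, an operator $d$, and a vector $e$ by
\begin{equation}\label{sdef}
s=\frac{\tr B}{504}\,,\qquad d=\frac{B-12s}{20}\,,\qquad \lr{e,x}=\frac{\tr(c_xd)}{21}\,,\qquad f=\frac{\tr (d^2)}{22}\,.
\end{equation}
We give $\C\oplus W\oplus\C p$ the commutative product with unit $1$ and
\begin{equation}\label{table}
x\cdot y=\lr{x,y}\,p+c_xy+\lr{dx,y}\,,\qquad x\cdot p=dx+\lr{e,x}\,,\qquad p\cdot p=e+f\,.
\end{equation}
Let $K_{[L_1,\ldots,L_a;b]}(c)$ be the coefficient of $p$ in
$$L_1\cdots L_a\cdot(24p+12s)^b\,,$$
where the factors are multiplied from right to left. It is a homogeneous polynomial in $c$ of degree $a+2b-2$. For instance,
$$K_{[L,L,L;0]}=c(L)\,,\qquad K_{[L,L,L,L;0]}=\lr{c_LL,c_LL}+2\lr{L,L}\lr{dL,L}\,.$$

\subsection{The formula}
Let $\kappa\in\A^k(\M_\Lambda)$ be a product of $\kappa$ classes, and let $K$ be the product of the corresponding polynomials. We write $K(\,\cdot\,,\ldots,\,\cdot\,)$ for the symmetric $k$-linear form which restricts to $K$ on the diagonal.

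\begin{theorem}\label{main}
For every $\ell$, every Noether-Lefschetz locus $\M_\Lambda$, and every choice of $G^0$ and $G^1$,
$$\kappa\,=\,\sum_{v_1,\ldots,v_k}K(\Phi_{v_1},\ldots,\Phi_{v_k})\;[v_1,\ldots,v_k]\ \in\ \A^k(\M_\Lambda)\,.$$
\end{theorem}

The sum is finite. Each coefficient is a polynomial in the inner products of the vectors $v_i$, $L_j$ and $H$, in the signs $\epsilon(v_i)$, and in finitely many coefficients of $\eta^{-24}$, $G^0$ and $G^1$.

Heegner cycles may be reducible, so generation by Noether-Lefschetz loci does not by itself connect the $\kappa$ classes to Siegel modular forms. The point is discussed by Li and Ye \cite{LY}. Theorem \ref{main} provides the connection.

\begin{corollary}\label{cor}
Every product of $\kappa$ classes of codimension $k$ on $\M_{2\ell}$ is an explicit finite combination of Fourier coefficients of Kudla's series of genus $k$.
\end{corollary}

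\subsection{The small diagonal}\label{diag}
Let $\X^n$ be the $n^{\text{th}}$ fiber product of the universal surface over $\M_{2\ell}$. Subscripts indicate pull-backs from the factors. We set
$$\mathsf{s}=\frac{\pi_*(c_2^2)}{576}\,,\qquad \pp=\frac{c_2}{24}-\frac{\mathsf s}2\,,\qquad \qq=\Delta_{12}-\pp_1-\pp_2\ \in\ \A^2(\X^2)\,.$$
The correspondence $\qq$ is a projector which cuts out $H^2$ in every fiber. The {\it cubic class}
$$\cc\ \in\ \A^4(\X^3)$$
is the result of applying $\qq$ to all three factors of the small diagonal $\Delta_{123}$.

A cubic form written in terms of $\lr{L,x}$ and $\lr{x,x}$ gives a class on $\X^3$: replace $\lr{L,x}$ by $\LL$ and $\lr{x,x}$ by $\qq$, on distinct factors, and average over the permutations of the factors. We thus obtain a class
$$\cc'\,=\,\sum_v\Phi_v\,[v]\ \in\ \A^4(\X^3)\,.$$

\begin{theorem}\label{small}
Let $\mathsf d$, $\mathsf e$, $\mathsf f$ be obtained from $\cc$ by the formulas \eqref{sdef}. Then
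$$\Delta_{123}\,=\,\sum_{\textup{cyclic}}\big(\pp_1\pp_2+\pp_1\qq_{23}+\mathsf d_{23}+\mathsf e_1\big)+\cc+\mathsf f\ \in\ \A^4(\X^3)\,.$$
Moreover, $\cc=\cc'$ in $H^8(\X^3,\C)$.
\end{theorem}

\subsection{Earlier work and scope}
On a fixed $K3$ surface, $\cc$ vanishes by the theorem of Beauville and Voisin \cite{BV}. The closest earlier result is the universal decomposition of \cite{PY}. We use its shape, but none of its coefficients. Our argument is therefore not an independent proof of the generation theorem. Cohomological generation is due independently to Bergeron and Li \cite{BL}. The classes $\pi_*(c_2^b)$ were studied by van der Geer and Katsura \cite{GK}, and the divisor $\kappa_{[H,H,H;0]}$ appears in \cite{MOP,FR}.

Several ideas come from elsewhere.
\begin{enumerate}
\item[$\bullet$] For curves, Kawazumi and Morita \cite{KM} express the $\kappa$ classes as contractions of one class along trivalent graphs.
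\item[$\bullet$] In codimension 1, heterotic duality predicts that triple intersections on a $K3$ fibration are the polynomial terms of a theta lift, see Harvey and Moore \cite{HM} and Borcherds \cite{B1}.
\item[$\bullet$] The comparison of geometric wall-crossing with indefinite theta series is modelled on the work of G\"ottsche and Zagier \cite{GZ} on Donaldson invariants.
\end{enumerate}

We do not prove the equality $\cc=\cc'$ in Chow. What we prove in Chow is that $\cc'$ may be substituted for $\cc$ in every contraction down to the base. We also do not settle the tautological conjecture of \cite{BL} for hyperk\"ahler varieties of higher dimension.

\section{The cubic class}

\subsection{Tensors}
We write $\int$ for $\pi_*$. Since $\int\pp=1$ and $\int\pp^2=0$, the correspondences $\pp_1$, $\qq$, $\pp_2$ are orthogonal projectors.

A {\it tensor with $n$ legs} is a Chow class on $\X^n$ which is fixed by $\qq$ in each factor. Two legs are {\it contracted} by restricting to the corresponding diagonal and integrating over it. The classes $\LL$ and $\qq$ are tensors, and
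\begin{enumerate}
\item[$\bullet$] the contraction of $\LL$ with $\LL'$ is the number $\lr{L,L'}$,
\item[$\bullet$] contraction with one leg of $\qq$ is the identity,
\item[$\bullet$] the contraction of the two legs of $\qq$ is 22.
\end{enumerate}
The last property follows from
\begin{equation}\label{qd}
\qq|_\Delta\,=\,c_2-2\pp\,=\,22\pp+12\mathsf s\,.
\end{equation}
Contractions of products of the classes $\LL$ and $\qq$ are therefore computed by linear algebra in $H^2(X,\C)$.

We use the notation of linear algebra for all tensors. A variable $x$ under the integral sign stands for a copy of $\qq$, with one leg on the factor of integration and the other leg free. So $\int x=\int x\pp=0$ and $\cc(x,y,z)=\int xyz$. By \eqref{qd}, the contraction of two legs of $\cc$ vanishes. The same holds for $\cc'$, since the forms $\Phi_v$ are harmonic.

\subsection{Multiplication}
Define tensors
$$\lr{\mathsf dx,y}=\int xy\pp\,,\qquad \lr{\mathsf e,x}=\int x\pp^2\,,\qquad \mathsf f=\int\pp^3\,.$$

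\begin{proposition}\label{mult}
The classes $\cc,\mathsf s,\mathsf d,\mathsf e,\mathsf f$ satisfy \eqref{sdef} and \eqref{table}. In particular, $\kappa=K(\cc)$ for every product $\kappa$ of $\kappa$ classes.
\end{proposition}

\begin{proof}
Every class $\alpha$ decomposes as $(\int\alpha)\,\pp+\qq_*\alpha+\int\alpha\pp$. Taking $\alpha=xy$, $x\pp$ and $\pp^2$ gives \eqref{table}.

Let $u,u'$ be two variables whose free legs are contracted, so that $uu'=22\pp+12\mathsf s$. Then $\tr\mathsf d=\int uu'\pp=12\mathsf s$. We evaluate
$$\int(xu)(u'y)\,,\qquad\int(xu)(u'\pp)\,,\qquad\int(\pp u)(u'\pp)$$
once by \eqref{qd} and once by \eqref{table}. The results are
\begin{align*}
22\lr{\mathsf dx,y}+12\mathsf s\lr{x,y}&=\tr(\cc_x\cc_y)+2\lr{\mathsf dx,y}\,,\\
22\lr{\mathsf e,x}&=\tr(\cc_x\mathsf d)+\lr{\mathsf e,x}\,,\\
22\,\mathsf f&=\tr(\mathsf d^2)\,.
\end{align*}
These are the last three formulas of \eqref{sdef}. The trace of the first equation is $528\mathsf s=\tr B+24\mathsf s$, which is the remaining formula. The final assertion follows from $c_2=24\pp+12\mathsf s$.
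\end{proof}

\subsection{Decomposable tensors}
A tensor is {\it decomposable} if it is a sum of push-forwards, from Noether-Lefschetz loci $\M_\Lambda$, of tensors of the form
$$\alpha\cdot(\text{exterior product of classes }\LL\text{ and }\qq)\,,\qquad\alpha\in\A^\star(\M_\Lambda)\,,\ L\in\Lambda\,.$$
The fiber product of two Noether-Lefschetz loci is a finite disjoint union of Noether-Lefschetz loci. By refined pull-back and the projection formula, decomposable tensors are closed under restriction to these loci, under exterior product, and under contraction. The tensor $\cc'$ is decomposable by definition.

\begin{proposition}\label{dec}
The tensor $\cc$ is decomposable.
\end{proposition}

\begin{proof}
By \cite[Corollary 4]{PY}, there is an extension $\mathcal H\in\A^1(\X)$ of $H$ for which
$$2\ell\cdot\Delta_{123}\,=\,\sum_{\text{cyclic}}\big(\mathcal H_1^2\Delta_{23}-\mathcal H_1^2\Delta_{12}\big)+\ldots\ \in\ \A^4(\X^3)\,.$$
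Each omitted term is the push-forward, from a proper Noether-Lefschetz locus, of a class on the locus times a product of diagonals, divisors of $\X$, and classes $c_2$. The product has codimension at most 3.

Apply $\qq$ to the three factors. A term which does not involve all three factors is annihilated. The surviving omitted terms contain either three divisors or a divisor and a diagonal, and their images are decomposable. With $z=\qq_*(\mathcal H^2)$, we obtain
$$2\ell\cdot\cc\,\equiv\, z_1\qq_{23}+z_2\qq_{13}+z_3\qq_{12}$$
modulo decomposable tensors. Contracting two legs gives $0\equiv24z$. So $z$ is decomposable, and hence $\cc$ is as well.
\end{proof}

\section{Flops}

\subsection{Period spaces}\label{per}
Let $\mathbb L$ be the $K3$ lattice. Given $\M_\Lambda$, a marking identifies $\Lambda$ with a sublattice of $\mathbb L$. Let $T=\Lambda^\perp$. Let $\cS_\Lambda$ be the stack quotient of the relevant component of the period domain of $T$ by the isometries of $\mathbb L$ which preserve the component and fix $\Lambda$ pointwise.

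The period map $\M_\Lambda\to\cS_\Lambda$ is \'etale and surjective. It is birational on coarse spaces by the Torelli theorem, because the signs $\epsilon(\delta)$ of the roots $\delta\in\Lambda$ are constant on $\M_\Lambda$. A rational function which trivializes the pull-back of a divisor thus trivializes the divisor, so
\begin{equation}\label{inj}
\Pic(\cS_\Lambda)\,\hookrightarrow\,\A^1(\M_\Lambda)\,.
\end{equation}

Let $F_{2\ell}$ be the coarse space of $\cS_{\Z H}$. The map $\M_{2\ell}\to F_{2\ell}$ is bijective on points, so $\A^1(\M_{2\ell})=\Pic(F_{2\ell})$. We define
$$\gamma_\ell\,=\,\kappa_{[H,H,H;0]}\ \in\ \Pic(F_{2\ell})\,.$$

We call $L\in\Lambda$ {\it positive} if it is primitive and lies in the component of the positive cone containing $H$. A positive class of degree $2\ell'$ defines a period map
$$\wp_L:\M_\Lambda\to\cS_\Lambda\to F_{2\ell'}\,,$$
whether or not $L$ is nef.

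\subsection{Change of model}

\begin{proposition}\label{flop}
For positive $L\in\Lambda$ of degree $2\ell'$,
$$\cc(L)\,=\,\wp_L^*\gamma_{\ell'}+\frac14\sum_{\delta}\big(\epsilon(\delta)-\sgn\lr{\delta,L}\big)\,h_\delta(L)\,[\delta]\ \in\ \A^1(\M_\Lambda)\,,$$
where the sum is over all roots $\delta\in\Pic(X)$.
\end{proposition}

\begin{proof}
We have $h_{-\delta}=-h_\delta$, and $h_\delta(L)=0$ when $\lr{\delta,L}=0$. The claim is therefore
\begin{equation}\label{fl}
\pi_*(\LL^3)\,=\,\wp_L^*\gamma_{\ell'}+\sum_{\epsilon(\delta)=1,\ \lr{\delta,L}<0}h_\delta(L)\,[\delta]\,.
\end{equation}
The roots in the sum separate $L$ from an ample class, so the sum is finite on every family of finite type.

Let $\mathcal P$ be the stack of all pairs $(X,L)$ with $L$ a primitive class of degree $2\ell'$ in the positive cone. It is smooth and contains $\M_{2\ell'}$ as a dense open substack. Both sides of \eqref{fl} are pulled back from an open substack of $\mathcal P$ of finite type. Here a branch of a root divisor which contains the image of $\M_\Lambda$ contributes the first Chern class $-\lambda$ of its normal bundle, in agreement with Section \ref{heeg}. We may thus prove \eqref{fl} on the open substack, and we may discard closed subsets of codimension 2.

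The locus where $L$ is not nef is a union of Noether-Lefschetz divisors $Z$. At the very general point of $Z$, the Picard rank is 2. The walls separating the ample cone from $L$ are then linearly ordered. Let $\delta_1,\ldots,\delta_u$ be the corresponding effective roots.

The class $\delta_1$ is represented by a smooth rational curve. By local Torelli, the curve does not deform to first order in the direction transverse to $Z$. So it has normal bundle $\mathcal O(-1)^{\oplus2}$ in the threefold over a transverse disk. We perform the Atiyah flop of the family of these curves over $Z$. The result is again a smooth family of $K3$ surfaces, with the same periods, whose ample cone over $Z$ is the adjacent chamber.

Let $\mathcal L'$ be the proper transform of $\LL$, and let $t=\lr{\delta_1,L}$. On the common blow-up, the changes in the two push-forwards below are supported over $Z$. Their multiplicities are given by the standard formulas for a threefold flop:
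$$\pi'_*(\mathcal L'^{\,3})=\pi_*(\LL^3)-t^3\,[Z]\,,\qquad \pi'_*(\mathcal L'\cdot c_2)=\pi_*(\LL\cdot c_2)+2t\,[Z]\,.$$
The normalized class is $\LL'=\mathcal L'-\frac{t}{12}[Z]$, and
$$\pi'_*(\LL'^{\,3})\,=\,\pi_*(\LL^3)-\big(t^3+\tfrac14\lr{L,L}\,t\big)[Z]\,=\,\pi_*(\LL^3)-h_{\delta_1}(L)\,[Z]\,.$$
We continue with $\delta_2,\ldots,\delta_u$, and treat every $Z$ in the same way. In the final family, $L$ is nef and the normalized cube is $\wp_L^*\gamma_{\ell'}$. Adding the changes gives \eqref{fl}.
\end{proof}

\section{Indefinite theta series}

\subsection{Overview}
Fix a choice of $G^0$ and $G^1$ in every degree. For positive $L\in\Lambda$, let $\Psi^L_v$ be defined by \eqref{Psi} with $L$ in place of $H$. Summing over the Heegner vectors with respect to $L$, we obtain a cubic form in $x\in\Lambda_\C$,
$$M_L(x)\,=\,\sum_v\Psi^L_v(x)\,[v]\ \in\ \Pic(\cS_\Lambda)\,.$$
We will show that $M_L$ has the same wall-crossing as the cubic class.

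\begin{proposition}\label{wall}
For positive $L\in\Lambda$,
$$M_H(x)-M_L(x)\,=\,\frac14\sum_\delta\big(\sgn\lr{\delta,H}-\sgn\lr{\delta,L}\big)\,h_\delta(x)\,[\delta]\,.$$
\end{proposition}

Let $\rho$ be the rank of $\Lambda$. We assume $\rho\leq19$, since $\Pic(\cS_\Lambda)=0$ otherwise. All Weil representations below refer to the quadratic form $-\frac12\lr{\,\cdot\,,\,\cdot\,}$, and $\mathfrak e_b$ is the basis vector of the coset of $b$.

\subsection{Borcherds' relations}
For $t\in T^\vee$, let $[t]$ be the hyperplane $t^\perp$ in the period domain if $\lr{t,t}<0$. Set $[0]=-\lambda$, and $[t]=0$ in the remaining cases. Each coefficient of
$$\Theta\,=\,\sum_{t\in T^\vee}[t]\,q^{-\lr{t,t}/2}\,\mathfrak e_t$$
defines a class in $\Pic(\cS_\Lambda)$.

The unimodular lattice $\mathbb L$ identifies $\Lambda^\vee/\Lambda$ with $T^\vee/T$ and puts the two Weil representations in duality. Write $\CT$ for the constant term in $q$. For every weakly holomorphic modular form $\varphi$ of weight $2-\frac{22-\rho}2=\frac\rho2-9$ for the Weil representation of $\Lambda$,
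\begin{equation}\label{bor}
\CT\,(\Theta\cdot\varphi)\,=\,0\ \in\ \Pic(\cS_\Lambda)\,.
\end{equation}
For integral $\varphi$, relation \eqref{bor} records the weight and the divisor of a Borcherds product \cite{B1,B2}. Such $\varphi$ span all weakly holomorphic forms by \cite{McG}.

\subsection{Jacobi-like series}\label{jac}
Let $D=\frac1{2\pi i}\partial_\tau$, and let $E_2=1-24q-\ldots$ be the Eisenstein series of weight 2. Consider a formal power series $F(\tau,x)$, in a vector $x$ of a quadratic space, with real analytic coefficients. We say $F$ is {\it Jacobi-like of weight $k$} if the part of degree $i$ in $x$ of
$$\exp\big(\tfrac1{24}E_2\lr{x,x}\big)\cdot F$$
transforms with weight $k+i$ for every $i$. The condition is the usual modular law of a theta function with elliptic variable $x/2\pi i$. We need three examples, each for the Weil representation of the lattice involved.

\vspace{6pt}
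\noindent{\bf (i)} For a negative definite even lattice $\Lambda_0$, the series
$$\sum_{u\in\Lambda_0^\vee}q^{-\lr{u,u}/2}e^{\lr{u,x}}\,\mathfrak e_u$$
is Jacobi-like of weight $\frac12\operatorname{rank}\Lambda_0$.

\vspace{6pt}
\noindent{\bf (ii)} For the lattice $\Z H$, write $x=wH$. Differentiation shows that $\partial_{\bar\tau}R^j_\mu$ equals
$$y^{-j-\frac12}\ \overline{\sum_{r\equiv\mu}r^{1-j}q^{r^2/4\ell}}$$
up to a constant independent of $\mu$. So $R^j$ is a nonholomorphic Eichler integral of a unary theta series of weight $\frac32-j$. Every such theta series is the shadow of a harmonic Maass form by \cite[Theorem 3.7]{BF}. The series $G^j$ of Section \ref{mock} therefore exist.

From $E''(u)=-2\pi uE'(u)$ and $Dy=-\frac1{4\pi}$, we obtain term by term
$$\partial_w^2R_\mu=-4\ell\,DR_\mu\,.$$
Extend $G^0$ and $G^1$ to a solution of the same equation,
$$G_\mu(\tau,w)\,=\,\sum_{i\geq0}(-4\ell D)^i\left(G^0_\mu\frac{w^{2i}}{(2i)!}+G^1_\mu\frac{w^{2i+1}}{(2i+1)!}\right).$$
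The even and odd parts of $G+R$ are the Cohen-Kuznetsov series of $G^0+R^0$ and $G^1+R^1$ in the variable $-\ell w^2$, the latter multiplied by $w$. The transformation law of these series \cite[Section 5.2]{Za2} follows from the chain rule and does not require holomorphy. Hence $G+R$ is Jacobi-like of weight $\frac12$.

\vspace{6pt}
\noindent{\bf (iii)} For positive $L$ of degree $2\ell'$, let $E_L(b)=E\big(\lr{b,L}\sqrt{y/\ell'}\big)$. The series
$$\vartheta\,=\,\sum_{b\in\Lambda^\vee}\Big(E_H\big(b+\tfrac x{4\pi y}\big)-E_L\big(b+\tfrac x{4\pi y}\big)\Big)\,q^{-\lr{b,b}/2}e^{\lr{b,x}}\,\mathfrak e_b$$
is Jacobi-like of weight $\frac\rho2$. Indeed, $\vartheta$ is obtained from Zwegers' completed indefinite theta function \cite[Chapter 2]{Zw} by expanding in the elliptic variables $(z,\bar z)$ and setting $x=-2\pi iz$ and $\bar z=0$. The last substitution preserves the modular law.

\subsection{Proof of Proposition \ref{wall}}
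For positive $L$ of degree $2\ell'$, define
$$A_L\,=\,\sum_{u,\mu}q^{-\lr{u,u}/2}e^{\lr{u,x}}\;G_\mu\Big(\tau,\frac{\lr{L,x}}{2\ell'}\Big)\,\mathfrak e_{u+\mu L/2\ell'}\,.$$
Here $G$ is the series of degree $2\ell'$. The sum is over $u\in\Lambda_\Q\cap L^\perp$ and $\mu\in\Z/2\ell'$ with $u+\frac{\mu}{2\ell'}L\in\Lambda^\vee$.

Let $\widehat A_L$ be the same series with $G+R$ in place of $G$. It is the product of examples (i) and (ii), transferred from the finite index sublattice $(\Lambda\cap L^\perp)\oplus\Z L$ to $\Lambda$. So $\widehat A_L$ is Jacobi-like of weight $\frac\rho2$. Let
$$I\,=\,\sum_{b\in\Lambda^\vee}\big(\sgn\lr{b,H}-\sgn\lr{b,L}\big)\,q^{-\lr{b,b}/2}e^{\lr{b,x}}\,\mathfrak e_b\,.$$
A vector $b$ which contributes to $I$ is nonzero and is orthogonal to a point of the segment from $H$ to $L$. Hence $\lr{b,b}<0$, and $I$ converges.

Writing $E=\sgn+(E-\sgn)$ in $\vartheta$, we find
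$$A_H-A_L-I\,=\,\widehat A_H-\widehat A_L-\vartheta\,.$$
The left side is holomorphic with finite principal part, and the right side is Jacobi-like. So the cubic part
$$\varphi\,=\,6\,\eta^{-24}\Big(\exp\big(\tfrac1{24}E_2\lr{x,x}\big)(A_H-A_L-I)\Big)_3$$
is weakly holomorphic of weight $\frac\rho2+3-12$, and \eqref{bor} applies.

To evaluate the relation, consider a series $F$ with homogeneous parts $F_i$ in $x$. Since $D\eta^{-24}=-E_2\,\eta^{-24}$ and derivatives have no constant term,
\begin{align*}
\mathcal C(F)&:=6\CT\Big[\eta^{-24}\Big(\exp\big(\tfrac1{24}E_2\lr{x,x}\big)F\Big)_3\Big]\\
&\phantom{:}=\sum_{n\geq-1}N(n)\,[q^{-n}]\Big(6F_3-\tfrac n4\lr{x,x}F_1\Big)\,.
\end{align*}
Relation \eqref{bor} reads $\mathcal C(\Theta\cdot A_H)-\mathcal C(\Theta\cdot A_L)=\mathcal C(\Theta\cdot I)$.

The product $\Theta\cdot A_H$ is a sum over the Heegner vectors $v=u+t$. In the notation of Section \ref{mock}, the contribution of $v$ to the coefficient of $q^{-n}$ is
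$$e^{a}\Big(g^0_\mu(-n-m)\cosh(\sqrt\varrho\,w)+g^1_\mu(-n-m)\frac{\sinh(\sqrt\varrho\,w)}{\sqrt\varrho}\Big)\,[v]\,.$$
Comparison with \eqref{Psi} gives $\mathcal C(\Theta\cdot A_H)=4M_H$. Likewise, $\mathcal C(\Theta\cdot A_L)=4M_L$.

Finally, $\Theta\cdot I$ is a sum over vectors $\beta=b+t\in\mathbb L$, and
$$\mathcal C(\Theta\cdot I)\,=\,\sum_\beta\big(\sgn\lr{\beta,H}-\sgn\lr{\beta,L}\big)\,N\big(\tfrac12\lr{\beta,\beta}\big)\,h_\beta(x)\,[\beta]\,.$$
Every $\beta$ which occurs has negative square. So only roots contribute, each with the factor $N(-1)=1$. \qed

\section{Proof of Theorem \ref{main}}

\subsection{Codimension 1}

\begin{proposition}\label{one}
For every $\M_\Lambda$ and all $L_1,L_2,L_3\in\Lambda$,
$$\cc(L_1,L_2,L_3)\,=\,\cc'(L_1,L_2,L_3)\ \in\ \A^1(\M_\Lambda)\,.$$
\end{proposition}

\begin{proof}
The number $\Psi_v(H)$ depends only on the invariants $(m,\mu)$ of $v$. In each degree, we may therefore define
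$$\xi_\ell\,=\,\gamma_\ell-\sum_v\Psi_v(H)\,[v]\ \in\ \Pic(F_{2\ell})\,.$$
Since $H$ is nef, $\epsilon(\delta)=\sgn\lr{\delta,H}$ whenever $\lr{\delta,H}\neq0$. So, for $x\in\Lambda$,
$$\cc'(x)\,=\,M_H(x)+\frac14\sum_\delta\big(\epsilon(\delta)-\sgn\lr{\delta,H}\big)\,h_\delta(x)\,[\delta]\,.$$
By Proposition \ref{wall}, the right side is unchanged when $H$ is replaced by any positive class $L$. Setting $x=L$ and subtracting from Proposition \ref{flop}, we obtain
\begin{equation}\label{key}
\cc(L)-\cc'(L)\,=\,\wp_L^*\,\xi_{\ell'}\,.
\end{equation}
Positive classes are Zariski dense in $\Lambda_\C$. It remains to show $\xi_\ell=0$ for every $\ell$.

Suppose $\Lambda$ has rank 3. Let $g$ be an isometry of $\Lambda$ which preserves the positive cone and acts trivially on $\Lambda^\vee/\Lambda$. Then $g$ extends to $\mathbb L$ by the identity on $T$, so $\wp_{gL}=\wp_L$. By \eqref{key}, the cubic form $\cc-\cc'$ on $\Lambda$ is invariant under $g$. These isometries form a lattice in $\mathrm O(1,2)$. By the Borel density theorem, $\cc-\cc'$ is invariant under $\mathrm{SO}(\Lambda_\C)$. The latter group has no invariant cubic form, so $\cc-\cc'$ vanishes on $\Lambda$.

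Taking $L=H$ in \eqref{key} and using \eqref{inj}, we see that $\xi_\ell$ vanishes on $\cS_\Lambda$ for every $\Lambda$ of rank 3. The Hodge class is a combination of Noether-Lefschetz divisors, both on $F_{2\ell}$ and on each such divisor, by \cite[Theorem 1.2]{BKPS}. Hence
$$\lambda^2\cdot\xi_\ell=0\ \in\ H^6(F_{2\ell},\C)\,.$$

We conclude by hard Lefschetz, as in \cite{Pe}. The variety $F_{2\ell}$ has quotient singularities, and its Baily-Borel boundary has codimension 18. So $H^2$ and $H^6$ agree with the intersection cohomology of the compactification, on which $\lambda$ is ample. Multiplication by $\lambda^2$ is thus injective on $H^2$. Since $H^1(F_{2\ell},\Q)=0$ by Kazhdan's theorem, $\Pic(F_{2\ell})$ injects into $H^2$. Therefore $\xi_\ell=0$.
\end{proof}

\subsection{Higher codimension}
By its definition, $K$ is a linear combination of graphs $\Gamma$ with $k$ trivalent vertices. A copy of the cubic form is placed at each vertex, the edges are contracted, and the free ends are contracted with the classes $L_i$. By Proposition \ref{mult}, $\kappa$ is the same combination of the classes $\Gamma(\cc,\ldots,\cc)$.

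We replace $\cc$ by $\cc'$ at one vertex at a time. Each step changes the class by
$$\Gamma(\cc',\ldots,\cc',\cc-\cc',\cc,\ldots,\cc)\,.$$
Delete the vertex carrying $\cc-\cc'$. By Proposition \ref{dec}, what remains is a decomposable tensor with three legs. The change is thus a sum of push-forwards, from Noether-Lefschetz loci, of classes of the two forms
$$\alpha\cdot(\cc-\cc')(L,L',L'')\qquad\text{and}\qquad\alpha\cdot\tr\big((\cc-\cc')_L\big)\,.$$
The first vanishes by Proposition \ref{one}. The second vanishes since $\cc$ and $\cc'$ are traceless. We obtain $\kappa=K(\cc')$.

Locally, the locus where a vector $v$ is algebraic is the zero scheme of a section of the dual of the Hodge bundle. By the excess intersection formula, the refined product of the classes $[v_1],\ldots,[v_k]$ is $[v_1,\ldots,v_k]$. On each component, the contractions are computed by linear algebra in $H^2(X,\C)$. Hence
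$$K(\cc')\,=\,\sum_{v_1,\ldots,v_k}K(\Phi_{v_1},\ldots,\Phi_{v_k})\,[v_1,\ldots,v_k]\,,$$
and Theorem \ref{main} follows. \qed

\subsection{Proof of Corollary \ref{cor}}
For $\Lambda=\Z H$, the coefficient in Theorem \ref{main} depends only on the Gram matrix of the $v_i$, the residues $\mu_i$, and the signs $\epsilon(v_i)$ of those $v_i$ which are roots. Fix the Gram matrix and the residues. We must remove the signs from a sum
$$\sum_{v_1,\ldots,v_k}\ \prod_{i\in J}\epsilon(v_i)\cdot[v_1,\ldots,v_k]\,.$$

Before multiplication by the excess power of $-\lambda$, the sum is a cycle. Its multiplicity along a component is computed by summing over the tuples on the very general surface $X$ of the component. The finite Weyl group of the roots in $H^\perp\cap\Pic(X)$ permutes these tuples. We may therefore average the product of signs over all Weyl chambers.

The chambers are congruent, so the average is the expectation of
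$$\prod_{i\in J}\sgn\lr{v_i,\zeta}$$
for a standard Gaussian vector $\zeta\in H^\perp\cap\Pic(X)_{\mathbb R}$. The expectation depends only on the Gram matrix. The sum is that number times a Heegner cycle. \qed

\section{Proof of Theorem \ref{small}}

\subsection{The decomposition}
The small diagonal is the integral, over an auxiliary factor $0$, of
$$\Delta_{01}\Delta_{02}\Delta_{03}\,=\,\prod_{i=1}^3(\qq_{0i}+\pp_0+\pp_i)\,.$$
Expanding the product and applying Proposition \ref{mult} gives the first assertion.

\subsection{Descent to the period space}
For the second assertion, we may pass to a neat level cover. Let $Y$ be the resulting smooth period space, and let $\M'\to Y$ be the period map. Let $\mathbb W$ be the local system of second cohomology.

The tensor $\cc-\cc'$ is symmetric and decomposable of codimension 4. Its cohomology class therefore has the form
\begin{equation}\label{sum}
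\sum_ZP_Z\,[Z]\ \in\ H^2(\M',\Sym^3\mathbb W)\,,
\end{equation}
where $Z$ runs over finitely many prime divisors. The coefficient $P_Z$ is a cubic form in $\lr{H,x}$, in $\lr{x,x}$, and, if $Z$ is the locus of a Heegner vector $v$, in $\lr{v,x}$.

A prime divisor of $Y$ has a single preimage in $\M'$, unless it is the hyperplane of a root $\delta\in H^\perp$. In that case there are two preimages $Z^\pm$, according to the sign $\epsilon(\delta)$. We claim $P_{Z^+}=P_{Z^-}$.

Choose a primitive hyperbolic sublattice of $\mathbb L$ of rank 4 which contains $H$ and $\delta$ and has no roots orthogonal to $H$ other than $\pm\delta$. It is obtained by adjoining to $H$ and $\delta$ a primitive negative definite plane in their orthogonal complement without short vectors, and saturating. Inside it, choose a primitive $\Lambda\ni H$ of rank 3 which neither contains $\delta$ nor is orthogonal to $\delta$.

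On the level cover of $\M_\Lambda$, the divisor $\delta^\perp$ again has two preimages. Rational functions, and divisors pulled back from the period space, have equal multiplicities along the two. For $x\in\Lambda$, the multiplicities of $\sum P_Z(x)[Z]$ differ by $P_{Z^+}(x)-P_{Z^-}(x)$. The difference vanishes by Proposition \ref{one}. The functions $\lr{H,x}$, $\lr{\delta,x}$ and $\lr{x,x}$ are algebraically independent on $\Lambda_\C$, so the claim follows.

Thus \eqref{sum} is the pull-back of a class $\omega\in H^2(Y,\Sym^3\mathbb W)$ of the same form.

\subsection{The Hodge index theorem}
The class $\omega$ is traceless. Its contractions with algebraic classes vanish on $Y$ and on every Noether-Lefschetz divisor, by Proposition \ref{one} and \eqref{inj}. So, by the projection formula, $\omega$ pairs to zero in $H^4(Y,\C)$ with every class of the form $\sum P_Z[Z]$.

Decompose $\Sym^3\mathbb W$ orthogonally into irreducible rational local systems for the orthogonal group of $H^\perp$. The components of $\omega$ in the trivial summands are contractions with $H$ and the metric, so they vanish. Let $\omega_0$ be the real or imaginary part of the component in a nontrivial summand $\mathbb V$. It is a real Hodge class, again of the form $\sum P_Z[Z]$. Hence $\lr{\omega_0,\omega_0}=0$.

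Let $\Sigma\subset Y$ be a general complete intersection surface in the Baily-Borel compactification. It is smooth and misses the boundary. By the Lefschetz theorem for smooth quasi-projective varieties, $\pi_1(\Sigma)=\pi_1(Y)$, and $H^2(Y,\mathbb V)$ injects into $H^2(\Sigma,\mathbb V)$. Since $H^4(\Sigma,\mathbb V)=0$, the class $\omega_0|_\Sigma$ is primitive. The Hodge-Riemann relations with coefficients \cite[Section 2]{Zu} force $\omega_0=0$. Therefore $\omega=0$. \qed

\section{Degree 2}

\subsection{The coefficients}
For $\ell=1$, we take $G^0=0$. By Zagier's theorem on class numbers \cite{Za1}, we may take
$$G^1_0=-\tfrac13+2q+\ldots\,,\qquad G^1_1=\tfrac43\,q^{3/4}+\ldots\,.$$
Only three types of Heegner vectors contribute:
$$\Phi_v=\begin{cases}
-2w^3+\frac18\lr{x,x}w&\text{if }m=0\,,\\[3pt]
a^2w-w^3+\frac1{12}\lr{x,x}w&\text{if }m=\frac14\,,\\[3pt]
-\frac14a^2w-\frac1{48}\lr{x,x}w+\frac14\epsilon(v)\big(a^3+\frac14\lr{x,x}a\big)&\text{if }m=1\,.
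\end{cases}$$
By Theorem \ref{main}, these three cubic forms determine all $\kappa$ classes on $\M_2$ and on its Noether-Lefschetz loci. We end with two checks which are independent of the proof.

\subsection{Codimension 1}
Let $Z(m)=\sum[v]$ be the sum over the vectors with invariant $m$. Theorem \ref{main} gives
$$\kappa_{[H,H,H;0]}\,=\,\tfrac74\lambda-\tfrac56Z(\tfrac14)-\tfrac1{24}Z(1)\,.$$
Off the unigonal divisor $Z(\frac14)$, the discriminant of plane sextics gives $Z(1)=150\lambda$. The right side is then $-\frac92\lambda$.

For comparison, take a double cover of $\mathbb P^2\times\mathbb P^1$ branched along a general divisor of bidegree $(6,2)$, and let $\mathcal H$ be the pull-back of a line. Degrees are computed after base change and resolution of the nodes, and are divided by the degree of the base change. Then $\lambda=1$ and $\mathcal H^3=0$. Since $\pi_*\mathcal O(\mathcal H)$ is trivial, Riemann-Roch gives $\mathcal H\cdot c_2=18$. The normalized cube is $0-\frac28\cdot18=-\frac92$.

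\subsection{Codimension 2}
Riemann-Roch for $\mathcal O_\X$ gives $\pi_*(c_2^2)=88\lambda^2$, see \cite{GK}. Equivalently, $\tr B=77\lambda^2$. We evaluate $\tr B$ on $\cc'$, again off the unigonal divisor. Let $[A_2]$ be the locus of surfaces with an $A_2$ configuration orthogonal to $H$, with multiplicity 1 in the period domain. The terms of $\cc'$ which contain $\epsilon$ and the terms which do not are orthogonal, and they contribute respectively
$$\tfrac{525}4\lambda^2-\tfrac14[A_2]\qquad\text{and}\qquad-\tfrac{217}4\lambda^2+\tfrac14[A_2]\,.$$
The sum is $77\lambda^2$.

\begin{thebibliography}{99}

\bibitem{BV} A.~Beauville and C.~Voisin, {\it On the Chow ring of a $K3$ surface}, J. Algebraic Geom. 13 (2004).

\bibitem{BL} N.~Bergeron and Z.~Li, {\it Tautological classes on moduli spaces of hyper-K\"ahler manifolds}, Duke Math. J. 168 (2019).

\bibitem{B1} R.~Borcherds, {\it Automorphic forms with singularities on Grassmannians}, Invent. Math. 132 (1998).

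\bibitem{B2} R.~Borcherds, {\it The Gross-Kohnen-Zagier theorem in higher dimensions}, Duke Math. J. 97 (1999); correction, 105 (2000).

\bibitem{BKPS} R.~Borcherds, L.~Katzarkov, T.~Pantev, and N.~Shepherd-Barron, {\it Families of $K3$ surfaces}, J. Algebraic Geom. 7 (1998).

\bibitem{BF} J.~Bruinier and J.~Funke, {\it On two geometric theta lifts}, Duke Math. J. 125 (2004).

\bibitem{BR} J.~Bruinier and M.~Westerholt-Raum, {\it Kudla's modularity conjecture and formal Fourier-Jacobi series}, Forum Math. Pi 3 (2015).

\bibitem{FR} G.~Farkas and R.~Rim\'anyi, {\it Quadric rank loci on moduli of curves and $K3$ surfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem{GK} G.~van der Geer and T.~Katsura, {\it Note on tautological classes of moduli of $K3$ surfaces}, Mosc. Math. J. 5 (2005).

\bibitem{GZ} L.~G\"ottsche and D.~Zagier, {\it Jacobi forms and the structure of Donaldson invariants for 4-manifolds with $b_+=1$}, Selecta Math. 4 (1998).

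\bibitem{HM} J.~Harvey and G.~Moore, {\it Algebras, BPS states, and strings}, Nuclear Phys. B 463 (1996).

\bibitem{KM} N.~Kawazumi and S.~Morita, {\it The primary approximation to the cohomology of the moduli space of curves and cocycles for the stable characteristic classes}, Math. Res. Lett. 3 (1996).

\bibitem{Ku} S.~Kudla, {\it Special cycles and derivatives of Eisenstein series}, in Heegner points and Rankin $L$-series, MSRI Publ. 49 (2004).

\bibitem{LY} Z.~Li and Z.~Ye, {\it Special cycles and Picard groups of Baily-Borel compactifications}, arXiv:2610.38187.

\bibitem{MOP} A.~Marian, D.~Oprea, and R.~Pandharipande, {\it Segre classes and Hilbert schemes of points}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).

\bibitem{McG} W.~McGraw, {\it The rationality of vector valued modular forms associated with the Weil representation}, Math. Ann. 326 (2003).

\bibitem{PY} R.~Pandharipande and Q.~Yin, {\it Relations in the tautological ring of the moduli space of $K3$ surfaces}, J. Eur. Math. Soc. 22 (2020). Numbering follows the July 2016 preprint.

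\bibitem{Pe} D.~Petersen, {\it A vanishing result for tautological classes on the moduli of $K3$ surfaces}, arXiv:1606.06716.

\bibitem{Za1} D.~Zagier, {\it Nombres de classes et formes modulaires de poids $3/2$}, C. R. Acad. Sci. Paris 281 (1975).

\bibitem{Za2} D.~Zagier, {\it Elliptic modular forms and their applications}, in The 1-2-3 of modular forms, Springer, 2008.

\bibitem{Zu} S.~Zucker, {\it Hodge theory with degenerating coefficients}, Ann. of Math. 109 (1979).

\bibitem{Zw} S.~Zwegers, {\it Mock theta functions}, thesis, Utrecht, 2002.

\end{thebibliography}

\end{document}
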